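\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[nameinlink,capitalise,noabbrev]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{quest}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\AH}{\mathrm{AH}}
\newcommand{\TN}{\mathrm{TN}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}

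\title{Simply connected stable gravitational instantons with generic holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\geqslant5$, we construct infinitely many simply connected
complete Ricci-flat spin manifolds with holonomy $\SO(n)$, cubic curvature decay
and finite energy which are strictly linearly stable, and dynamically stable
under the Ricci flow. Stability therefore does not force special holonomy on a
simply connected gravitational instanton, even in the presence of a bounded
Killing field.

In dimension $4$, the same construction gives simply connected strictly stable
Ricci-flat ALF orbifolds with holonomy $\SO(4)$ and two isolated cyclic
singularities.

The metrics consist of an Atiyah-Hitchin core which repels Taub-NUT cores of the
opposite orientation. A twist along short circles balances this repulsion and
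removes the negative modes that such an equilibrium would otherwise have.
\end{abstract}

\maketitle

\section{Introduction}

By a gravitational instanton we mean a complete noncompact Ricci-flat manifold of
dimension $n\geqslant4$ whose curvature tends to zero at infinity and has finite
energy $\int|\Rm|^2$. These metrics serve as saddle points in Euclidean gravity,
as Kaluza-Klein solitons and as singularity models, and in each of these roles
one needs to know whether they are stable.

One general source of stability is known: a parallel spinor \cite{DWW}. Acharya
conjectured that it is the only one on compact simply connected Ricci-flat
manifolds \cite[Conjecture~2]{Acharya}. Ozuch \cite{Ozuch} put forward the
noncompact version of this problem, and asked in particular whether stability
forces a $4$-dimensional gravitational instanton to be locally hyperk\"ahler. The
direct counterpart of Acharya's conjecture is the following.

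\begin{quest}\label{q:main}
Does every stable, simply connected gravitational instanton have special holonomy?
\end{quest}

\Cref{thm:main} below gives a negative answer in every dimension $n\geqslant5$,
and \cref{thm:orbifold} gives one for $4$-dimensional orbifolds.

The evidence so far pointed the other way. The Schwarzschild instanton is
unstable \cite{GPY}, and so are all Hermitian non-K\"ahler ALF instantons that
are not half-flat \cite{BO}. Ozuch \cite{Ozuch} proved that a stable ALF
$4$-manifold with a bounded Killing field is locally hyperk\"ahler, which covers
the toric metrics of Li-Sun \cite{LS}. For $n\geqslant5$, he proved that on a
stable manifold asymptotic to $\R^{n-1}\times S^1$, a Killing field asymptotic to
the circle direction is parallel. Stability without special holonomy was known in
the conical setting, where the energy is infinite: the singular cone over
$\mathbb{CP}^2$ is stable \cite{HHS}. On the other hand, B\"ohm's smooth
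asymptotically conical metrics are unstable in low dimensions \cite{AK}. To our
knowledge, no simply connected stable gravitational instanton with generic
holonomy was known in any dimension.

\subsection{Stability of gravitational instantons}

We follow the sign conventions of \cite{Ozuch}. The Laplacian
$\Delta=-\tr\nabla^2$ is nonnegative, and on symmetric $2$-tensors
\[
 \cE_gf=\nabla^*\nabla f-2\mathring{\Rm}_gf,\qquad
 \cQ_g(f)=\int_M\bigl(|\nabla f|^2-2\langle\mathring{\Rm}_gf,f\rangle\bigr)\,dv_g .
\]
We call a Ricci-flat metric \emph{strictly stable} if, for some $c>0$,
\begin{equation}\label{eq:strict}
 \cQ_g(f)\geqslant c\int_M|\nabla f|^2\,dv_g
\end{equation}
for every symmetric $2$-tensor $f$ which tends to zero at infinity and has
$\nabla f\in L^2$. No symmetry and no gauge condition is imposed on $f$.

\subsection{Stability without holonomy reduction}

An ALF model is a metric $b=dr^2+r^2g_{S^2}+\eta^2$ on $(r_1,\infty)\times L$,
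where $L\to S^2$ is a circle bundle and $\eta$ is a connection form.

\begin{theorem}\label{thm:main}
For all $n\geqslant5$ and $d\geqslant1$, there is a complete, simply connected,
Ricci-flat spin manifold $(M^n,g)$ with $b_2(M)=d$ and the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The metric $g$ is strictly stable.
\item Its holonomy group is $\SO(n)$.
\item A finite cover of the end of $M$ is asymptotic to the product of an ALF
model and a flat torus $T^{n-4}$:
\begin{equation}\label{eq:end}
 |\nabla^l(g-b-g_{T^{n-4}})|=\cO(r^{-1-l})\qquad\text{for }l\geqslant0 .
\end{equation}
In particular the volume growth is cubic, $|\Rm_g|=\cO(r^{-3})$, and the energy
is finite.
\item There are $n-4$ commuting, pointwise independent, bounded Killing fields.
\end{enumerate}
\end{theorem}

The stability persists at the nonlinear level.

\begin{corollary}\label{cor:flow}
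Let $g$ be as in \cref{thm:main}. If a smooth metric is close enough to $g$ in
$L^2\cap L^\infty$, then its Ricci-DeTurck flow with background $g$ exists for
all time and converges to $g$ uniformly, with all derivatives.
\end{corollary}

In dimension $4$, two singular points remain.

\begin{theorem}\label{thm:orbifold}
For every large integer $N\equiv1\pmod 6$, there is a complete, strictly stable,
Ricci-flat $4$-orbifold with holonomy $\SO(4)$ whose end satisfies \eqref{eq:end}
on a finite cover. It has exactly two singular points, with cyclic groups of
orders $N$ and $N+4$, and its regular part is simply connected.
\end{theorem}

We do not decide Question~\ref{q:main} for smooth $4$-manifolds, and we make no
claim about compact manifolds. \Cref{sec:limits} explains what stops the
construction in dimension $4$.

\subsection{Idea of proof}

The Atiyah-Hitchin manifold looks at infinity like a Taub-NUT space of negative
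mass. Adding Taub-NUT centers of the same orientation produces the hyperk\"ahler
$D_k$ instantons. This picture is due to Sen \cite{Sen1}, and was made rigorous
by the gluing constructions of Foscolo \cite{Foscolo} and Schroers-Singer
\cite{SS}. We add centers of the \emph{opposite} orientation. As in the work of
Brendle-Kapouleas \cite{BK}, the gluing is then obstructed. Here the obstruction
is a force: a center at distance $p$ has a potential energy proportional to
$+1/p$.

Twisting the identifications by a rotation around an axis adds a constant force
along that axis. This is how a Kaluza-Klein monopole and antimonopole are held
apart \cite{DGGH,Sen2}. Their potential $-1/p$ is concave and their equilibrium
is unstable. Our potential is convex, so the equilibrium is stable along the axis.

Since $1/|x|$ is harmonic, the two transverse translations should then be
unstable. However, they have nonzero weight under the rotation. We perform the
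twist along an extra circle which is much shorter than the twisting angle. Every
tensor of nonzero weight must then oscillate rapidly, and has positive energy.
The resulting torus bundle is nontrivial, and its total space is smooth and
simply connected. Circle bundles over orbifolds are used to a similar effect in
special holonomy \cite{Foscolo2}.

We build approximate solutions in \cref{sec:approx}, correct them in
\cref{sec:existence}, and prove their stability in \cref{sec:stability}. The
uniform linear estimates are proved in Appendix~\ref{sec:analysis}.

\section{Gluing hyperk\"ahler metrics of opposite orientations}\label{sec:approx}

\subsection{A superposition ansatz}

On $\R^3$ we use Cartesian coordinates $(x_1,x_2,x_3=z)$, cylindrical coordinates
$(\rho,\phi,z)$, the radius $r$ and the polar angle $\vartheta$. Let $U_\pm$ be
axisymmetric harmonic functions and $c>0$. Where $H>0$, consider
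\begin{equation}\label{eq:ansatz}
 H|dx|^2+H^{-1}\eta^2,\qquad H=c+U_++U_-,\qquad
 \eta=d\theta+A\,d\phi,\qquad d\eta=*d(U_+-U_-).
\end{equation}
If $U_-=0$ or $U_+=0$, this is a hyperk\"ahler Gibbons-Hawking metric. For the
orientation $\eta\wedge dx_1\wedge dx_2\wedge dx_3$, the curvature is self-dual
in one case and anti-self-dual in the other.

Put $e^0=H^{-1/2}\eta$, $e^a=H^{1/2}dx_a$ and
$e^a\cdot e^b=\frac12(e^a\otimes e^b+e^b\otimes e^a)$. For a covector $\xi$ on
$\R^3$, define
\begin{align*}
 \cT_\pm(\xi)={}&\tfrac12\xi_3\,(e^1\cdot e^1+e^2\cdot e^2-e^3\cdot e^3-e^0\cdot e^0)\\
 &-(\xi_1e^1+\xi_2e^2)\cdot e^3\mp(\xi_1e^2-\xi_2e^1)\cdot e^0 .
\end{align*}
These expressions are equivariant under rotations around the $z$-axis, and
\begin{equation}\label{eq:pairings}
 \langle\cT_-(\xi),\cT_-(\xi')\rangle=\xi\cdot\xi',\qquad
 \langle\cT_+(\xi),\cT_-(\xi')\rangle=\xi_3\xi_3'.
\end{equation}

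\begin{lemma}\label{lem:ansatz}
In the coframe $(e^a)$, the Ricci tensor of \eqref{eq:ansatz} is $H^{-3}$ times a
constant bilinear expression in $dU_+$ and $dU_-$. On the horizontal lifts of the
coordinate fields, the Einstein tensor is
\begin{equation}\label{eq:Einstein}
 G_{ab}=-H^{-2}\bigl(\partial_aU_+\partial_bU_-+\partial_aU_-\partial_bU_+
        -(dU_+\cdot dU_-)\delta_{ab}\bigr).
\end{equation}
The function $z$ is harmonic, and
\begin{equation}\label{eq:Hessian}
 \nabla^2z=H^{-2}\bigl(\cT_+(dU_+)+\cT_-(dU_-)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Set $V=H^{-1}$ and $\tau=V^2*d\eta=H^{-2}d(U_+-U_-)$. With Euclidean operators on
the right, the standard reduction along a Killing field \cite{GH} reads
\begin{gather*}
 \Ric(e_0,e_0)=\tfrac12\Delta V+\frac{|dV|^2+|\tau|^2}{2V},\qquad
 \Ric(e_0,e_a)=\pm\tfrac12(*d\tau)_a,\\
 G_{ab}=-\frac1{2V^2}\Bigl(\partial_aV\partial_bV-\tau_a\tau_b
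        -\tfrac12(|dV|^2-|\tau|^2)\delta_{ab}\Bigr).
\end{gather*}
Substitution gives $\Ric(e_0,e_0)=-2H^{-3}dU_+\cdot dU_-$,
$d\tau=4H^{-3}dU_+\wedge dU_-$, and \eqref{eq:Einstein}. The gradient of $z$ is
the horizontal lift of $H^{-1}\partial_z$, so
$\mathcal L_{\nabla z}\eta=H^{-1}\iota_{\partial_z}d\eta$. Computing half the Lie
derivative of the metric gives \eqref{eq:Hessian}, which is trace-free.
\end{proof}

We use two complete hyperk\"ahler manifolds. In both, $\phi$ and $\theta$ have
period $2\pi$, and changing $c$ is a homothety.

The Taub-NUT space $\TN_c$ is \eqref{eq:ansatz} with $U_+=0$, $U_-=1/(2r)$, and
$A+\frac12\cos\vartheta$ a constant in $\frac12+\Z$.

The Atiyah-Hitchin manifold $\AH_c$ is the moduli space of centered
$2$-monopoles. We need the following facts, see \cite{AH,GM} and
\cite[Section~1.4 and Appendix~A]{SS}. The group $\SO(3)$ acts isometrically with
principal stabilizer $\Z_2^2$. There is one singular orbit, an $\mathbb{RP}^2$,
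onto which $\AH_c$ retracts. The end $\{r\geqslant r_*\}$ is equivariantly
identified with the quotient of \eqref{eq:ansatz}, where
\[
 U_+=-2/r,\qquad U_-=0,\qquad A=-2\cos\vartheta,
\]
by $(x,\theta)\mapsto(-x,-\theta)$. The two metrics, and their K\"ahler forms,
differ by terms which decay exponentially with all derivatives. The
$\theta$-circle generates $\pi_1(\AH_c)=\Z_2$.

\subsection{The spaces}

Fix $k=n-4\geqslant0$ and $m\geqslant k+1$, with $m=1$ if $k=0$. Let
$N\equiv1\pmod6$ be large, and put
\[
 R=\sqrt N,\qquad S=R^{4/5},\qquad a_j=m+1-j\quad(1\leqslant j\leqslant m).
\]
Unless stated otherwise, constants depend only on $k$ and $m$. Fix a small
$\varepsilon=\varepsilon(m)>0$. The centers are the points $q_j=(0,0,p_j)$, where
$p=(p_1,\dots,p_m)$ ranges over the cube
\begin{equation}\label{eq:cube}
 |p_j/R-a_j^{-1/2}|\leqslant\varepsilon .
\end{equation}

Let $\Phi=\partial_\phi$, $K=\partial_\theta$ and $Y_a=\partial_{y_a}$ be the
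standard basis of $\R^2\times\R^k$. If $k\geqslant1$, set
\begin{equation}\label{eq:u}
 u_j=-2a_jR^{-2}\Phi+R^{-3}
 \begin{cases}Y_j,&j<k,\\ a_jY_k,&j\geqslant k.\end{cases}
\end{equation}
Thus $u_j=a_ju_m$ for $j\geqslant k$. The $u_j$ generate a group $\Lambda'$ with
basis $u_1,\dots,u_{k-1},u_m$, and we put $\Lambda_0=\Z\Phi\oplus\Lambda'$. If
$k=0$, set $u_1=-2R^{-2}\Phi$ and $\Lambda_0=\Z\,\Phi/N$. In both cases
$\Lambda_0$ is a lattice in $\R\Phi\oplus\R^k$ which contains $\Phi$ but not
$\Phi/2$. Define
\[
 \Lambda=\Lambda_0\oplus\Z K,\qquad \T=\R^{2+k}/2\pi\Lambda,\qquad
 \T_0=(\R\Phi\oplus\R^k)/2\pi\Lambda_0,
\]
and, for $0\leqslant j\leqslant m$,
\[
 v_j=\Phi+(2+j)K+u_1+\dots+u_j=:(1+\alpha_j)\Phi+(2+j)K+s_j,\qquad s_j\in\R^k .
\]
Note that $\alpha_j-\alpha_{j-1}=-2a_jR^{-2}$ and $s_j=\cO(R^{-3})$. Let
$\bar v_j$ be obtained from $v_j$ by changing $K$ to $-K$.

Take the product of $\T$ with the part $\{r\geqslant r_*\}$ of the half-plane
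$\{(\rho,z):\rho\geqslant0\}$. Let $I_j=\{\rho=0,\ p_j\leqslant z\leqslant p_{j+1}\}$,
where $p_0=0$ and $p_{m+1}=\infty$. Collapse the circle generated by $v_j$ over
$I_j$, and the one generated by $\bar v_j$ over $-I_j$. On the resulting space
$\widetilde M_1$, the involution
\[
 \iota(\rho,z,\phi,\theta,y)=(\rho,-z,\phi+\pi,-\theta,y)
\]
is free because $\Phi/2\notin\Lambda_0$. Put $M_1=\widetilde M_1/\iota$. Let
$M_0$ be the quotient of $\{r\leqslant2r_*\}\times\R^k\subset\AH\times\R^k$ by
$2\pi\Lambda_0$, acting by rotations and translations. Since $v_0=\Phi+2K$, the
two spaces agree over $\{r_*\leqslant r\leqslant2r_*\}$, and we set
$M=M_0\cup M_1$. The torus $\T_0$ acts on $M$. From now on, \emph{invariant}
means $\T_0$-invariant.

\begin{proposition}\label{prop:topology}
If $k\geqslant1$, then $M$ is a smooth simply connected spin manifold with
$b_2(M)=m-k$. If $k=0$, then $M$ has exactly two singular points, with cyclic
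groups of orders $N$ and $N+4$, and its regular part is simply connected.
\end{proposition}

\begin{proof}
Let $k\geqslant1$. The images of $v_{j-1}$ and $v_j$ form a basis of
$\Lambda/\Lambda'=\Z\Phi\oplus\Z K$. Hence $M$ is smooth, and the $k$-torus
generated by $\Lambda'$ acts freely on it. The quotient $X$ is the $4$-manifold
given by the same construction with $k=0$, $\Lambda_0=\Z\Phi$ and all $u_j=0$.

Each $v\in\Lambda$ defines a closed orbit $[v]$, and these loops generate
$\pi_1(\widetilde M_1)$. Hence $\pi_1(M_0\cap M_1)\to\pi_1(M_1)$ is onto, and so
is $\pi_1(M_0)\to\pi_1(M)$. The group $\pi_1(M_0)=\Z_2\times\Z^k$ is generated by
$[K]$ and the $[u_j]$. In $M$ every $[v_j]$ vanishes, so $[K]+[u_j]=0$ for all
$j$. Since $u_{m-1}=2u_m$, we get $[u_m]=0$, then $[K]=0$, and finally
$\pi_1(M)=1$.

It follows that $X$ is simply connected. It has one end and Euler characteristic
$1+m$, so $b_2(X)=m$. The homotopy sequence of $M\to X$ gives $b_2(M)=m-k$. The
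two triples of $2$-forms $e^0\wedge e^a\pm e^b\wedge e^c$, with $(a,b,c)$ cyclic,
are preserved by $\iota$. Near the Atiyah-Hitchin core, one of them is homotopic
to the triple of K\"ahler forms. One of the bundles $\Lambda^\pm X$ is therefore
trivial away from the $m$ centers. Thus $X$ is spin, and so is $M$.

Let $k=0$ and $e=\Phi/N$. The vectors $v_0=Ne+2K$ and $v_1=(N-2)e+3K$ are
primitive and have determinant $N+4$. This gives an isolated cyclic singularity
at $q_1$. Since $N$ is odd, $\Z_N$ acts on $\AH$ with one fixed point and freely
elsewhere. As above, the fundamental group of the regular part is generated by
$[e]$ and $[K]$, with $N[e]=2[K]=0$ and $[K]=2[e]$. It is trivial.
\end{proof}

\subsection{The approximate metrics}

Let $(r_j,\vartheta_j)$ and $(\bar r_j,\bar\vartheta_j)$ be polar coordinates
around $q_j$ and $-q_j$, and let $r_0=r$. Points of $M_1$ are represented with
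$z\geqslant0$. Fix a smooth invariant weight $w\geqslant1$, comparable to $1$ on
$M_0$ and to $1+\min_ir_i$ on $M_1$, with $|dw|\leqslant C$. When we write that a
tensor is $\cO(F)$, we mean that its $l$-th derivative is bounded by
$C_lFw^{-l}$ for every $l$. Fix also a cutoff $\chi\geqslant0$ equal to $1$ on
$[0,1]$ and to $0$ on $[2,\infty)$.

We use \eqref{eq:ansatz} with $c=1$ and
\[
 U_+=-\frac2r,\qquad U_-=\sum_{j=1}^m\Bigl(\frac1{2r_j}+\frac1{2\bar r_j}\Bigr),\qquad
 A=-2\cos\vartheta-\frac12\sum_{j=1}^m(\cos\vartheta_j+\cos\bar\vartheta_j).
\]
Then $A=-(2+j)$ on $I_j$. To adapt this metric to the vectors $v_j$, choose a
function $(\alpha,s)$ on the half-plane minus the points $\pm q_j$, with values
in $\R\times\R^k$ and even in $z$, such that:
\begin{itemize}
\item it equals $(\alpha_j,s_j)$ near the interior of $I_j$, vanishes for
$r\leqslant\varepsilon R$, and equals $(\alpha_m,s_m)$ for $r\geqslant2R$;
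\item on $\{r_j\leqslant\varepsilon R\}$ it depends only on $\vartheta_j$;
\item $(R^2\alpha,R^3s)$ is a smooth function of $(\rho,z,p)/R$ which is
independent of $R$.
\end{itemize}
With $\varpi=d\phi/(1+\alpha)$, define on $M_1$
\begin{equation}\label{eq:outer}
 \hat g=H(d\rho^2+\rho^2\varpi^2+dz^2)+H^{-1}(d\theta+A\varpi)^2+|dy-s\varpi|^2 .
\end{equation}
Where $(\alpha,s)$ is constant, a linear change of $(\phi,y)$ identifies $\hat g$
locally with the product of \eqref{eq:ansatz} and $\R^k$. Near $I_j$, this change
sends $v_j$ to $\partial_\phi+(2+j)\partial_\theta$. So $\hat g$ is smooth away
from the centers. Where $(\alpha,s)$ is not locally constant, we have
$w\leqslant C\rho$ and $w\leqslant CR$, and $\hat g$ differs from such a product
by $\cO(R^{-2})$.

Near $q_j$, use the linear coordinates $(\phi',\theta',y')$ in which
\[
 v_{j-1}=\partial_{\phi'}+(1+j)\partial_{\theta'},\qquad
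 v_j=\partial_{\phi'}+(2+j)\partial_{\theta'},\qquad Y_a=\partial_{y_a'} .
\]
The matrix of this change of coordinates is $I+\cO(R^{-2})$. It presents a
neighborhood of the center as a quotient of a domain in $\TN\times\R^k$. The
vector $\partial_{\phi'}=(2+j)v_{j-1}-(1+j)v_j$ has no $K$-component. Hence
invariant tensors correspond exactly to tensors on this domain which are preserved
by $\partial_{\phi'}$ and by the translations of $\R^k$.

Let $c_j$ be the value of $H-1/(2r_j)$ at $q_j$, and let $c_0$ be the value of
$H+2/r$ at the origin. These numbers are $1+\cO(R^{-1})$. On
$\{1\leqslant r_j\leqslant2\}$, the metric $\hat g$ differs from that of
$\TN_{c_j}\times\R^k$ by $\cO(R^{-2})$. This holds up to the axis, because the
two coordinate systems are adapted to the same collapsing vectors. We interpolate
between the two metrics there. Near the origin, we first add to $\hat g$ the
exponentially small term of $\AH_{c_0}$, multiplied by $\chi(r/\sqrt R)$. On
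$\{r_*\leqslant r\leqslant2r_*\}$ the result is $\cO(R^{-2})$-close to
$\AH_{c_0}\times\R^k$, and we interpolate again.

This defines a complete invariant metric $g_0$ on $M$. We have
$dU_+\otimes dU_-=\cO(w^{-2}(w+R)^{-2})$, so Lemma~\ref{lem:ansatz} gives
\begin{equation}\label{eq:errors}
 \Rm_{g_0}=\cO(w^{-3}),\qquad \Ric_{g_0}=\cO\bigl(w^{-2}(w+R)^{-2}\bigr).
\end{equation}
We also read from \eqref{eq:outer} that
\begin{equation}\label{eq:Killing}
 |\Phi|\leqslant Cw,\qquad|\nabla\Phi|\leqslant C,\qquad
 \langle Y_a,Y_b\rangle=\delta_{ab},\qquad|\nabla Y_a|\leqslant CR^{-2}w^{-2}.
\end{equation}
As $R\to\infty$, the lifts of $g_0$ around the $m+1$ cores converge smoothly on
compact sets to $\AH_1\times\R^k$ or $\TN_1\times\R^k$.

All integrals, including $\cQ$, will be taken with respect to the normalized
measure $d\mu=2\pi\,dv/\operatorname{vol}(\T)$. For $\T$-invariant integrands and
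the metric $\hat g$, it is $H(1+\alpha)^{-1}$ times the Lebesgue measure of
$\R^3$. For invariant integrands near a core, it converges to a fixed multiple of
the volume of $\AH_1$ or $\TN_1$.

\section{Balancing the centers}\label{sec:existence}

\subsection{The Einstein equation modulo obstructions}

Let $\cH$ be the space of tensors with
$\|f\|_{\cH}^2=\int(|\nabla f|^2+w^{-2}|f|^2)\,d\mu<\infty$. Compactly supported
tensors are dense in it. Let $C^{l,\gamma}_\delta$, for a fixed $\gamma\in(0,1)$,
be the scale-invariant H\"older space of tensors bounded by a multiple of
$w^{-\delta}$. Its local norms are computed on local covers of balls of radius
comparable to $w$. Near the cores these are the covers described above, and
elsewhere they are given by the exponential map. By \eqref{eq:errors}, the
Schauder estimates in these spaces are uniform in $R$.

For $1\leqslant j\leqslant m$, put
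\[
 \bar o_j=\chi(2r_j)\nabla^2_{g_0}z,\qquad
 \ell_j(f)=\int\langle f,\bar o_j\rangle_{g_0}\,d\mu_{g_0},\qquad
 \Omega_j=\{r_j\leqslant4S\}.
\]

\begin{proposition}[Appendix~\ref{sec:analysis}]\label{prop:linear}
Let $g$ be an invariant metric with $g-g_0=\cO(R^{-4/3}w^{-2/3})$. For $R$ large,
the following hold uniformly in $R$ and $p$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Invariant functions $u\in\cH$ satisfy
$\int w^{-2}u^2\,d\mu\leqslant C\int|du|^2\,d\mu$.
\item If $f\in\cH$ is invariant and $\ell_j(f)=0$ for all $j$, then
$\cQ_g(f)\geqslant c\|f\|_{\cH}^2$.
\item For every invariant $\psi\in C^{0,\gamma}_{8/3}$, there are a unique
invariant $f\in C^{2,\gamma}_{2/3}$ and a unique $\lambda\in\R^m$ with
$\cE_{g_0}f=\psi+\sum_j\lambda_j\bar o_j$ and $\ell_j(f)=0$ for all $j$. Moreover
$\|f\|_{C^{2,\gamma}_{2/3}}+|\lambda|\leqslant C\|\psi\|_{C^{0,\gamma}_{8/3}}$.
\item If an invariant function $\zeta$ on $\Omega_j$ vanishes on
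$\partial\Omega_j$ and $|\Delta_g\zeta|\leqslant w^{-8/3}$, then
$|\zeta|\leqslant Cw^{-2/3}$.
\end{enumerate}
\end{proposition}

We solve the equation modulo obstructions in Bianchi gauge, as in \cite{Biquard}.
Let $W$ be the vector field $g$-dual to $\delta_{g_0}g+\frac12d\tr_{g_0}g$, and
let $P(g)=2\Ric_g+\mathcal L_Wg$. Then
\begin{equation}\label{eq:expansion}
 P(g_0+h)=2\Ric_{g_0}+\cE_{g_0}h+\Ric_{g_0}*\,h+\mathcal N(h),
\end{equation}
where $\mathcal N(h)$ is a sum of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and
$\Rm*\,h*h$, with coefficients depending smoothly on $h$. By \eqref{eq:errors},
$\|\Ric_{g_0}\|_{C^{0,\gamma}_{8/3}}\leqslant CR^{-4/3}$.
Proposition~\ref{prop:linear}(c), the contraction principle and elliptic
regularity give an invariant $h=h(p)$ and $\lambda=\lambda(p)$ with
\begin{equation}\label{eq:solution}
 P(g_0+h)=\sum_j\lambda_j\bar o_j,\qquad h=\cO(R^{-4/3}w^{-2/3}).
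\end{equation}
For fixed $R$, we identify the spaces with different $p$ by compactly supported
equivariant diffeomorphisms which are translations in $z$ near the centers. All
the data then depend continuously on $p$ in the weighted norms, and so does
$\lambda(p)$.

\subsection{The force on a center}

\begin{lemma}\label{lem:force}
Uniformly on the cube \eqref{eq:cube},
\[
 \lambda_j\,\ell_j(\nabla^2_{g_0}z)=8\pi\bigl(p_j^{-2}-a_jR^{-2}\bigr)+o(R^{-2}).
\]
\end{lemma}

\begin{proof}
All operators in this proof are those of $g_0$. We pair \eqref{eq:solution} with
$o_j=\chi(r_j/S)\nabla^2z=\cO(w^{-2})$. On $\Omega_j$ we have
$\Delta z=\cO(R^{-2}w^{-1})$, and therefore
\[
 \cE\nabla^2z=\nabla^2\Delta z+\nabla\Ric*\,dz+\Ric*\nabla^2z=\cO(R^{-2}w^{-3}).
\]
The cutoff adds $\cO(S^{-4})$ on $\{S\leqslant r_j\leqslant2S\}$. Hence
\[
 \Bigl|\int\langle\cE h,o_j\rangle\,d\mu\Bigr|
 \leqslant CR^{-4/3}(R^{-2}+S^{-5/3})\leqslant CR^{-8/3}.
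\]
The last two terms of \eqref{eq:expansion} also contribute $\cO(R^{-8/3})$. In
$\int\langle\Ric,o_j\rangle\,d\mu$, the region $r_j\geqslant S$ contributes
$\cO(R^{-2}S^{-1})$, and replacing $\Ric$ by the Einstein tensor $G$ costs
$\cO(R^{-4}\log R)$. Since $G$ is divergence-free,
\begin{equation}\label{eq:flux}
 \lambda_j\,\ell_j(\nabla^2z)=2\int_{r_j=S}G(\nabla z,\mathbf n)+o(R^{-2}),
\end{equation}
where $\mathbf n$ is the outer unit normal.

On this sphere, $G$ is the sum of two terms, up to an error $o(R^{-2}S^{-2})$.
The first is the Einstein tensor of \eqref{eq:ansatz}. To leading order
$dU_+=2p_j^{-2}dz$ and $dU_-=-\frac12S^{-2}dr_j$. Then \eqref{eq:Einstein} gives
$G(\partial_z,\mathbf n)=p_j^{-2}S^{-2}$, and the flux is $4\pi p_j^{-2}$.

The second term comes from the variation of $(\alpha,s)$. Up to
$\cO(R^{-2}S^{-3})$, its horizontal part is the Einstein tensor of the cone
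\[
 dr_j^2+r_j^2(d\vartheta_j^2+\sigma^2d\phi^2),\qquad
 \sigma=\frac{\sin\vartheta_j}{1+\alpha(\vartheta_j)},
\]
which equals $r_j^{-2}(1+\sigma''/\sigma)\,dr_j^2$. Its flux is
\[
 2\pi\int_0^\pi(\sigma''+\sigma)\cos\vartheta\,d\vartheta
 =2\pi\Bigl(\frac1{1+\alpha_{j-1}}-\frac1{1+\alpha_j}\Bigr)
 =-4\pi a_jR^{-2}+\cO(R^{-4}).
\]
Inserting the two fluxes in \eqref{eq:flux} proves the lemma.
\end{proof}

\begin{theorem}\label{thm:existence}
For $R$ large, there is $p$ in the cube \eqref{eq:cube} such that $g=g_0+h(p)$ is
Ricci-flat. This metric satisfies \eqref{eq:end} on a finite cover of its end.
\end{theorem}

\begin{proof}
We have $\ell_j(\nabla^2_{g_0}z)>0$. By Lemma~\ref{lem:force}, $\lambda_j$ has
opposite signs on the two faces of the cube where $p_j$ is extremal. The
Poincar\'e-Miranda theorem gives $p$ with $\lambda(p)=0$, that is,
$2\Ric_g=-\mathcal L_Wg$. The Bianchi identity then yields
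$\nabla^*\nabla W=\Ric_g(W)$. Here $W=\cO(w^{-5/3})$ and
$|\Ric_g|\leqslant CR^{-4/3}w^{-2}$, so
\[
 \int|\nabla W|^2\,d\mu\leqslant CR^{-4/3}\int w^{-2}|W|^2\,d\mu .
\]
Proposition~\ref{prop:linear}(a), applied to $|W|$, gives $W=0$. Thus $\Ric_g=0$.

We now fix $R$ and allow constants to depend on it. At infinity,
\eqref{eq:expansion} gives $\Delta|h|\leqslant Cr^{-10/3}$. Comparison with
$r^{-1}-r^{-4/3}$ and Schauder estimates give $h=\cO(r^{-1})$. For $r\geqslant2R$,
the metric $g_0$ is locally the product of \eqref{eq:ansatz} and $\R^k$. The first
factor is $b+\cO(r^{-1})$, for the ALF model whose circle bundle has degree
$2(m+2)$. Since $R^2$ is an integer, $\Lambda_0\cap\R^k$ has rank $k$. Together
with $v_m$ and $K$, it generates a sublattice of finite index in $\Lambda$. The
corresponding cover of the end of $\widetilde M_1$ is a global product with a
flat torus.
\end{proof}

\section{Stability and proof of the main theorems}\label{sec:stability}

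In this section $g$ is the Ricci-flat metric of \cref{thm:existence}. After
complexification, $\cH$ splits into weight spaces for $\T_0$. These are
orthogonal for both $\cQ_g$ and the norm, so we treat them separately.

\subsection{Tensors of nonzero weight}

\begin{lemma}\label{lem:weights}
For $R$ large, every $f\in\cH$ of nonzero weight satisfies
$\cQ_g(f)\geqslant\frac12\|f\|_{\cH}^2$.
\end{lemma}

\begin{proof}
We have $\mathcal L_Zf=i\nu(Z)f$ for a nonzero linear form $\nu$ which is
integral on $\Lambda_0$. We claim that $|\nu(Z)|\geqslant R$ for some
$Z\in\{\Phi,Y_1,\dots,Y_k\}$. If $k=0$, then $\nu(\Phi)$ is a nonzero multiple of
$N$. Let $k\geqslant1$. If $\nu(\Phi)=0$, then by \eqref{eq:u} the $\nu(Y_a)$ lie
in $R^3\Z$, and one of them is nonzero. If $1\leqslant|\nu(\Phi)|<R$, then
\[
 |\nu(Y_k)|=R^3\,\bigl|\nu(u_m)+2R^{-2}\nu(\Phi)\bigr|\geqslant2R,
\]
because $\nu(u_m)$ is an integer. This proves the claim.

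By \eqref{eq:Killing} and \eqref{eq:solution}, $|Z|\leqslant Cw$ and
$|\nabla Z|\leqslant C$ for the metric $g$. Thus
$|\nabla_Zf|\geqslant(R-C)|f|$, and $|\nabla f|^2\geqslant cR^2w^{-2}|f|^2$
pointwise. This dominates the curvature term, which is at most $Cw^{-3}|f|^2$.
\end{proof}

\subsection{Translations of the centers}

By Proposition~\ref{prop:linear}(b), only $m$ invariant directions remain. They
move the centers along the axis, and $\cQ_g$ is of order $R^{-3}$ on them. To
compute such a small quantity, we use exact solutions of $\cE_gf=0$ near the
cores. Only the far field then enters.

\begin{proposition}\label{prop:modes}
There are invariant tensors $f_1,\dots,f_m=\cO(w^{-2})$ such that the matrix
$(\ell_i(f_j))$ is invertible and
\begin{align}
 \int w^2|\cE_gf_j|^2\,d\mu&=\cO(R^{-16/5}),\label{eq:residual}\\
 \int\langle\cE_gf_j,f_l\rangle\,d\mu&=\frac{8\pi}{p_j^3}\,\delta_{jl}+\cO(R^{-16/5}).
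 \label{eq:matrix}
\end{align}
\end{proposition}

\begin{proof}
\emph{The inner tensors.} Let $z+\zeta_j$ be the $g$-harmonic function on
$\Omega_j$ with boundary values $z$. On $\Omega_j$ we have
$\Delta_gz=\cO(R^{-4/3}w^{-5/3})=\cO(R^{-4/3}Sw^{-8/3})$.
Proposition~\ref{prop:linear}(d) and interior estimates give
$\zeta_j=\cO(R^{-4/3}Sw^{-2/3})$ on $\{r_j\leqslant3S\}$. Since $g$ is
Ricci-flat, $\cE_g\nabla^2=\nabla^2\Delta$ on functions. Therefore
\[
 J_j=\nabla_g^2(z+\zeta_j)\quad\text{satisfies}\quad
 \cE_gJ_j=0,\qquad J_j=\nabla_{g_0}^2z+\cO(R^{-8/15}w^{-8/3}).
\]
By \eqref{eq:Hessian}, on $\{S\leqslant r_j\leqslant2S\}$,
\begin{equation}\label{eq:J}
 J_j=\cT_+(dU_+)+\cT_-(dU_-)+\cO(S^{-3}).
\end{equation}
Here and below, $\cT_\pm$ is formed with the cylindrical orthonormal coframe of
\eqref{eq:outer}.

\emph{The outer tensors.} Put $U_j=1/(2r_j)-1/(2\bar r_j)$ and $D_j=\cT_-(dU_j)$.
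Since $U_j$ is odd, $D_j$ is preserved by $\iota$. With $\chi_i=\chi(r_i/S)$ for
$0\leqslant i\leqslant m$, and $\chi_0=1$ on $M_0$, define
\[
 f_j=\chi_jJ_j+\Bigl(1-\sum_{i=0}^m\chi_i\Bigr)D_j .
\]
Then $f_j=\cO(w^{-2})$. The matrix $(\ell_i(f_j))$ is diagonal, and its diagonal
entries have positive limits. Moreover $\cE_gf_j=0$ wherever some
$r_i\leqslant S$, and on $M_0$. On the annulus $\{S\leqslant r_i\leqslant2S\}$,
\eqref{eq:J} gives
\[
 f_j=D_j+\chi_iB_{ij}+\cO(S^{-3}),\qquad
 B_{ij}=\delta_{ij}\cT_+(dU_+)+\cT_-\bigl(d(\delta_{ij}U_--U_j)\bigr).
\]

Using the cylindrical coframe, we regard $D_j$ and $B_{ij}$ as axisymmetric
tensor fields on flat $\R^3\times\R$. Their Cartesian components are harmonic.
The poles at $q_i$ cancel in $B_{ij}$, so $B_{ij}$ is smooth and of size
$R^{-2}$ on the whole ball $\{r_i\leqslant\varepsilon R\}$. Where all
$r_i\geqslant S$, the metric $g$ and this identification differ from their flat
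counterparts, on local covers, by
$\cO(w^{-1})+\cO(R^{-4/3}w^{-2/3})=\cO(S^{-1/3}w^{-2/3})$. In that region we thus
have
\begin{equation}\label{eq:Ef}
 \cE_gf_j=\sum_{i=0}^m\Delta_{\R^3}(\chi_iB_{ij})+\cO(S^{-1/3}w^{-14/3}).
\end{equation}
The $i$-th term of the sum is supported in the $i$-th annulus and is
$\cO(R^{-2}S^{-2})$. Hence the integral in \eqref{eq:residual} is
$\cO(R^{-4}S+S^{-5})=\cO(R^{-16/5})$.

\emph{The pairing.} On the $i$-th annulus,
$f_l=\delta_{il}\cT_-\bigl(d\frac1{2r_l}\bigr)+\cO(R^{-2})$ and
$d\mu=(1+\cO(S^{-1}))\,dx$. So \eqref{eq:Ef} gives
\[
 \int\langle\cE_gf_j,f_l\rangle\,d\mu
 =\int_{\R^3}\Bigl\langle\Delta_{\R^3}(\chi_lB_{lj}),
   \cT_-\Bigl(d\frac1{2r_l}\Bigr)\Bigr\rangle\,dx+\cO(R^{-4}S+S^{-4}).
\]
Both error terms equal $R^{-16/5}$. Since
$\Delta_{\R^3}\frac1{2r_l}=2\pi\delta_{q_l}$, the integral on the right is
\[
 -2\pi\sum_{a=1}^3\partial_a\langle B_{lj},\cT_-(dx_a)\rangle(q_l).
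\]
By \eqref{eq:pairings}, the $\cT_-$ part of $B_{lj}$ contributes the Laplacian of
a harmonic function, which is zero. The $\cT_+$ part contributes
$-2\pi\delta_{jl}\,\partial_z^2U_+(q_j)=8\pi p_j^{-3}\delta_{jl}$.
\end{proof}

The positive sign in \eqref{eq:matrix} comes from the negative mass of the
Atiyah-Hitchin metric.

\begin{theorem}\label{thm:stability}
For $R$ large, $\cQ_g(f)\geqslant cR^{-3}\|f\|_{\cH}^2$ for every symmetric
$2$-tensor $f\in\cH$. In particular, $g$ is strictly stable.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:weights}, we may assume that $f$ is invariant. Write
$f=\sum_jt_jf_j+f'$ with $\ell_j(f')=0$ for all $j$.
Propositions~\ref{prop:linear}(b) and~\ref{prop:modes} give
\[
 \cQ_g(f)\geqslant cR^{-3}|t|^2-CR^{-8/5}|t|\,\|f'\|_{\cH}+c\|f'\|_{\cH}^2 .
\]
Since $R^{-16/5}=o(R^{-3})$, the middle term is absorbed by the other two. The
norms $\|f_j\|_{\cH}$ are bounded, so the inequality follows.

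Finally, suppose that $f$ tends to zero at infinity and $\nabla f\in L^2$.
Applying the inequality to the compactly supported tensors $(|f|-\epsilon)_+\,g$
and letting $\epsilon\to0$ shows that $f\in\cH$. This proves \eqref{eq:strict}.
\end{proof}

\subsection{Holonomy and conclusion}

\begin{proof}[Proof of \cref{thm:main,thm:orbifold}]
Take $m=k+d$ if $k\geqslant1$. The bounded Killing fields are $Y_1,\dots,Y_k$. In
view of Proposition~\ref{prop:topology} and \cref{thm:existence,thm:stability},
it only remains to compute the holonomy for $R$ large.

Join a point of the Atiyah-Hitchin core to a point of the first Taub-NUT core by
a curve which follows $I_0$. Choose both points so that the limiting curvature is
nonzero there. By \eqref{eq:Killing} and \eqref{eq:solution}, the integral of
$|\nabla Y_a|$ along this curve tends to zero as $R\to\infty$. So the oriented
$4$-plane orthogonal to the $Y_a$ is parallel along it, up to $o(1)$. In the
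limit, the curvature takes values in one factor of
$\mathfrak{so}(4)=\mathfrak{su}(2)_+\oplus\mathfrak{su}(2)_-$ at one endpoint,
and in the other factor at the other endpoint.

If $k=0$, neither half of the Weyl tensor vanishes identically. A nonzero
trace-free symmetric endomorphism of $\mathfrak{su}(2)_\pm$ has rank at least
$2$, so its image generates $\mathfrak{su}(2)_\pm$. The holonomy is $\SO(4)$.

Let $k\geqslant1$. As a representation of $\mathfrak{so}(4)$, the space of
spinors of $\R^n$ is a sum of copies of the two half-spin representations. A
nonzero element of $\mathfrak{su}(2)_\pm$ is invertible on one of them and zero
on the other. Hence no unit spinor is annihilated by both limiting curvatures,
and $g$ has no parallel spinor for $R$ large.

Suppose that $M$ were a nontrivial Riemannian product. One factor is not flat,
and curvature decay forces the other to be compact. Being simply connected, that
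factor is not flat either. Then both factors are compact, which is absurd. So $g$
is irreducible by de Rham's theorem. It is Ricci-flat and not flat, hence not
symmetric. By Berger's list, its holonomy is $\SO(n)$, $\mathrm{SU}(n/2)$,
$\mathrm{Sp}(n/4)$, $\mathrm G_2$ or $\mathrm{Spin}(7)$. All of these except
$\SO(n)$ fix a spinor \cite{Wang}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flow}]
We follow the usual energy argument, see \cite{DK}. The metric $g$ is now fixed,
and it has bounded geometry by \eqref{eq:end}. By \cite{Simon}, if the initial
perturbation is at most a small $\epsilon_1$ in $L^\infty$, then the flow
$g+f(t)$ exists for a uniform time $t_1$, with $|f|\leqslant C\epsilon_1$ and
$|\nabla^lf|\leqslant C_lt^{-l/2}$. It solves
\[
 \partial_tf=-\cE_gf+\nabla(f*\nabla f)+\nabla f*\nabla f+\Rm*\,f*f .
\]
Pair this equation with $e^{-2\kappa w}f$, apply \cref{thm:stability} to
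$e^{-\kappa w}f$, and let $\kappa\to0$. Since $|\Rm|\leqslant Cw^{-2}$, the
nonlinear terms are absorbed when $\epsilon_1$ is small, and
\[
 \|f(t)\|_{L^2}^2+c\int_0^t\|\nabla f\|_{L^2}^2\,dt'\leqslant\|f(0)\|_{L^2}^2 .
\]
For $t\geqslant t_1/2$, the gradient bound gives
$\|f\|_{L^\infty}\leqslant C\|f\|_{L^2}^{2/(n+2)}$. This is less than
$\epsilon_1$ if $\|f(0)\|_{L^2}$ is small. The flow can therefore be restarted
indefinitely, with uniform bounds on all derivatives. These bounds and the energy
inequality force $\nabla f\to0$ uniformly. Since $\|f\|_{L^2}$ stays bounded and
balls of large radius have uniformly large volume, $f\to0$ uniformly.
Interpolation gives the convergence of the derivatives.
\end{proof}

\section{Remarks on the scope of the construction}\label{sec:limits}

\subsection{Comparison with the instability theorems}

Our examples have bounded Killing fields which are not parallel, and their volume
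growth is $r^3$. The splitting theorem of \cite{Ozuch} in dimensions
$n\geqslant5$ concerns ends of volume growth $r^{n-1}$. \Cref{thm:main} shows
that it does not extend to all ends with faster than quadratic curvature decay.
The orbifolds of \cref{thm:orbifold} have a dihedral end, on which the asymptotic
circle field $K$ is only defined up to sign.

\subsection{Smooth four-manifolds}

The Hessian of the potential $-U_+$ at $q_j$ has eigenvalues $4p_j^{-3}$,
$-2p_j^{-3}$ and $-2p_j^{-3}$. The first one appears in \eqref{eq:matrix}. The
other two correspond to the transverse translations, which Lemma~\ref{lem:weights}
excludes. When $n\geqslant5$, the rotation responsible for this is combined with
a translation, and acts freely. When $n=4$ there is no extra direction, and it
fixes a point in each core. These are the two singularities of
\cref{thm:orbifold}. A smooth simply connected example in dimension $4$ would
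need a different mechanism.

\appendix

\section{Analysis on the glued spaces}\label{sec:analysis}

We first record a barrier. Let
\[
 \Theta=r^{-2/3}+\sum_j\bigl(r_j^{-2/3}+\bar r_j^{-2/3}\bigr),
\]
and fix $C_0>0$. We have $\Delta_{\R^3}r^{-2/3}=\frac29r^{-8/3}$. For $L$ and $R$
large, and $g$ as in Proposition~\ref{prop:linear}, it follows that on
$\{w\geqslant L\}$ the function $\Theta$ is comparable to $w^{-2/3}$ and
\begin{equation}\label{eq:barrier}
 (\Delta_g-C_0w^{-3})\Theta\geqslant cw^{-8/3},\qquad
 (\Delta_g-C_0w^{-3})(1+\Theta)\geqslant0 .
\end{equation}
The second inequality gives the comparison principle for $\Delta_g-C_0w^{-3}$ on
$\{w\geqslant L\}$, for functions tending to zero at infinity. The first gives
$\Delta_g\Theta\geqslant cw^{-2}\Theta$, and hence the Hardy inequality
\begin{equation}\label{eq:Hardy}
 \int|du|^2\,d\mu\geqslant c\int w^{-2}u^2\,d\mu
 \qquad\text{for $u$ compactly supported in }\{w>L\}.
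\end{equation}
The same statements hold on $\AH_1$ and $\TN_1$, with $\Theta=r^{-2/3}$.

\begin{lemma}\label{lem:models}
Let $Z$ be $\AH_1$ or $\TN_1$. Consider symmetric $2$-tensors on $Z\times\R^k$
which are translation invariant and have finite $\cH$-norm over $Z$. On this
space $\cQ$ is nonnegative, and it is coercive on any closed complement of its
kernel. The kernel is trivial for $\AH_1$. For $\TN_1$ it is spanned by
$\nabla^2x_1,\nabla^2x_2,\nabla^2z$.
\end{lemma}

\begin{proof}
By \eqref{eq:Hardy} and $|\Rm|\leqslant Cw^{-3}$, the form $\cQ$ is a compact
perturbation of a coercive form. It is therefore enough to prove nonnegativity
and to find the kernel.

A tensor splits into functions, $1$-forms on $Z$, and a trace-free tensor on $Z$.
On the first two types $\cQ=\int|\nabla\cdot|^2$, and no nonzero parallel section
has finite $\cH$-norm. Orient $Z$ so that the K\"ahler forms $\omega_a$ are
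self-dual. A trace-free tensor is $\sum_a\omega_a\circ\beta_a$ with $\beta_a$
anti-self-dual, and $\cE$ acts on each $\beta_a$ as the Hodge Laplacian. Hence
$\cQ\geqslant0$, and the kernel consists of the triples of closed anti-self-dual
forms in $\cH$.

Let $\beta$ be such a form. It tends to zero at infinity by the mean value
inequality. The refined Kato inequality
$|\nabla\beta|^2\geqslant\frac32|d|\beta||^2$ of \cite{Seaman} gives
$\Delta|\beta|^{1/2}\leqslant C_0w^{-3}|\beta|^{1/2}$ weakly. Comparison with
$r^{-1}-r^{-3/2}$ shows that $|\beta|\leqslant Cr^{-2}$, so $\beta\in L^2$.

Hitchin \cite[Section~4.2]{Hitchin} proved that the space of $L^2$ harmonic forms
is one-dimensional on Taub-NUT space and on the double cover of $\AH$. In the
second case, the generator restricts to a nonzero multiple of the area form on
the central sphere. The deck transformation acts antipodally on this sphere, so
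the form does not descend to $\AH$. The kernel is thus trivial for $\AH_1$ and
three-dimensional for $\TN_1$. In the latter case it contains the Hessians of the
three harmonic coordinates, which are independent.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
We begin with (b). Given $L$ large and $\epsilon>0$, use logarithmic cutoffs to
choose invariant functions $\varphi_0,\dots,\varphi_m,\varphi_\infty$ with
$\sum_i\varphi_i^2=1$ and $\sum_i|d\varphi_i|^2\leqslant\epsilon w^{-2}$. We
require $\varphi_\infty$ to vanish on $\{w\leqslant L\}$, and each other
$\varphi_i$ to be supported in a neighborhood of the $i$-th core whose size is
independent of $R$. Then
\[
 \cQ_g(f)\geqslant\sum_i\cQ_g(\varphi_if)-\epsilon\int w^{-2}|f|^2\,d\mu .
\]
By \eqref{eq:Hardy} and Kato's inequality,
$\cQ_g(\varphi_\infty f)\geqslant(c-C/L)\int w^{-2}|\varphi_\infty f|^2\,d\mu$.

The other pieces lift to the models, to which $g$ converges on their supports. On
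$\TN_1$, the part of the kernel preserved by $\partial_{\phi'}$ is spanned by
$\nabla^2z$, and the limit of $\ell_j$ is positive on this tensor. Since
$\ell_j(\varphi_jf)=\ell_j(f)=0$, Lemma~\ref{lem:models} gives
$\cQ_g(\varphi_if)\geqslant c\|\varphi_if\|_{\cH}^2$ for
$0\leqslant i\leqslant m$ and $R$ large. The constant $c$ does not depend on $L$
or $\epsilon$.

Choosing $L$ large, then $\epsilon$ small, then $R$ large, we get
$\cQ_g(f)\geqslant c\int w^{-2}|f|^2\,d\mu$. Since $|\Rm|\leqslant Cw^{-2}$, this
implies (b). The same argument for the Dirichlet energy of functions proves (a).

For (c), normalize $\|\psi\|_{C^{0,\gamma}_{8/3}}=1$. Then
$\int w^2|\psi|^2\,d\mu\leqslant C\int w^{-10/3}\,d\mu\leqslant C$. By (b) and
the Lax-Milgram theorem, there is a unique solution $(f,\lambda)$ with $f\in\cH$,
and $\|f\|_{\cH}\leqslant C$. Testing the equation against $\bar o_j$ gives
$|\lambda|\leqslant C$. Interior estimates on the models bound $|f|$ uniformly on
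$\{w\leqslant L\}$, and $f$ tends to zero at infinity by the mean value
inequality. On $\{w\geqslant L\}$ we have
$(\Delta-C_0w^{-3})|f|\leqslant Cw^{-8/3}$, so \eqref{eq:barrier} gives
$|f|\leqslant C\Theta$. Schauder estimates complete the bound. Uniqueness holds
because $C^{2,\gamma}_{2/3}\subset\cH$.

For (d), extend $\zeta$ by zero. Integration by parts and (a) give
$\|\zeta\|_{\cH}\leqslant C$. As in (c), this bounds $\zeta$ on
$\{w\leqslant L\}$, and comparison with $\Theta$ gives the estimate on the rest
of $\Omega_j$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Acharya} B.~S. Acharya, \emph{Supersymmetry, Ricci flat manifolds and
the string landscape}, arXiv:1906.06886.

\bibitem{AK} S.~B. Angenent and D.~Knopf, \emph{Infinite-dimensional dynamical
instabilities of noncompact stationary Ricci flow solutions}, arXiv:2503.12210.

\bibitem{AH} M.~Atiyah and N.~Hitchin, \emph{The geometry and dynamics of
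magnetic monopoles}, Princeton University Press, 1988.

\bibitem{Biquard} O.~Biquard, \emph{D\'esingularisation de m\'etriques
d'Einstein.~I}, Invent. Math. \textbf{192} (2013).

\bibitem{BO} O.~Biquard and T.~Ozuch, \emph{Instability of conformally K\"ahler,
Einstein metrics}, preprint, 2023.

\bibitem{BK} S.~Brendle and N.~Kapouleas, \emph{Gluing Eguchi-Hanson metrics and
a question of Page}, Comm. Pure Appl. Math. \textbf{70} (2017).

\bibitem{DWW} X.~Dai, X.~Wang and G.~Wei, \emph{On the stability of Riemannian
manifold with parallel spinors}, Invent. Math. \textbf{161} (2005).

\bibitem{DK} A.~Deruelle and K.~Kr\"oncke, \emph{Stability of ALE Ricci-flat
manifolds under Ricci flow}, J. Geom. Anal. \textbf{31} (2021).

\bibitem{DGGH} F.~Dowker, J.~P. Gauntlett, G.~W. Gibbons and G.~T. Horowitz,
\emph{Nucleation of $p$-branes and fundamental strings}, Phys. Rev. D
\textbf{53} (1996).

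\bibitem{Foscolo} L.~Foscolo, \emph{ALF gravitational instantons and collapsing
Ricci-flat metrics on the K3 surface}, J. Differential Geom. \textbf{112} (2019).

\bibitem{Foscolo2} L.~Foscolo, \emph{Complete noncompact $\mathrm{Spin}(7)$
manifolds from self-dual Einstein $4$-orbifolds}, Geom. Topol. \textbf{25} (2021).

\bibitem{GH} G.~W. Gibbons and S.~W. Hawking, \emph{Classification of
gravitational instanton symmetries}, Comm. Math. Phys. \textbf{66} (1979).

\bibitem{GM} G.~W. Gibbons and N.~S. Manton, \emph{Classical and quantum dynamics
of BPS monopoles}, Nuclear Phys. B \textbf{274} (1986).

\bibitem{GPY} D.~J. Gross, M.~J. Perry and L.~G. Yaffe, \emph{Instability of flat
space at finite temperature}, Phys. Rev. D \textbf{25} (1982).

\bibitem{HHS} S.~Hall, R.~Haslhofer and M.~Siepmann, \emph{The stability
inequality for Ricci-flat cones}, arXiv:1111.4981.

\bibitem{Hitchin} N.~Hitchin, \emph{$L^2$-cohomology of hyperk\"ahler quotients},
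Comm. Math. Phys. \textbf{211} (2000), arXiv:math/9909002.

\bibitem{LS} M.~Li and S.~Sun, \emph{Gravitational instantons and harmonic maps},
arXiv:2507.15284.

\bibitem{Ozuch} T.~Ozuch, \emph{Stability of gravitational instantons with a
bounded Killing vector field}, arXiv:2608.31008.

\bibitem{SS} B.~Schroers and M.~Singer, \emph{$D_k$ gravitational instantons as
superpositions of Atiyah-Hitchin and Taub-NUT geometries}, arXiv:2004.02759.

\bibitem{Seaman} W.~Seaman, \emph{Harmonic two-forms in four dimensions}, Proc.
Amer. Math. Soc. \textbf{112} (1991).

\bibitem{Sen1} A.~Sen, \emph{A note on enhanced gauge symmetries in M- and string
theory}, J. High Energy Phys. (1997).

\bibitem{Sen2} A.~Sen, \emph{Strong coupling dynamics of branes from M-theory},
arXiv:hep-th/9708002.

\bibitem{Simon} M.~Simon, \emph{Deformation of $C^0$ Riemannian metrics in the
direction of their Ricci curvature}, Comm. Anal. Geom. \textbf{10} (2002).

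\bibitem{Wang} M.~Y. Wang, \emph{Parallel spinors and parallel forms}, Ann.
Global Anal. Geom. \textbf{7} (1989).

\end{thebibliography}

\end{document}
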